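# A subexponential bound for the monogenizations and binary forms of an order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an order in a number field of degree $n$ has at most $\exp(Cn^{39/40}\log^2 n)$ inequivalent power bases. The same bound holds for the number of classes of binary $n$-ic forms with a given invariant order. The constant $C$ is absolute, and there is no hypothesis on the discriminant or the Galois group. The best previous bounds had the shape $\exp(Cn^2)$.

## 1. Introduction

Let $R$ be an order in a number field $K$ of degree $n\ge4$. A *monogenization* of $R$ is a class of elements $\beta$ with $\mathbb Z[\beta]=R$, modulo $\beta\sim\pm\beta+c$ for $c\in\mathbb Z$.

More generally, suppose $\mathbb Q(\beta)=K$. Let $f_\beta=a_0x^n+\dots+a_ny^n$ be the primitive integral form with $a_0>0$ and $f_\beta(\beta,1)=0$. Its *invariant order* $R_\beta\subset K$ has basis
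$$1,\quad a_0\beta,\quad a_0\beta^2+a_1\beta,\quad\dots,\quad a_0\beta^{n-1}+\dots+a_{n-2}\beta .$$
It equals $\mathbb Z[\beta]$ when $\beta$ is integral. A *rational monogenization* of $R$ is a $\mathrm{GL}_2(\mathbb Z)$-class of elements $\beta$ with $R_\beta=R$. The basic question is how far the ring determines the form.

**Previous results.** For $n=4$, Wood [W1] identified classes of binary quartic forms with quartic rings equipped with a monogenized cubic resolvent. Bhargava [Bh] deduced that a quartic order comes from at most $10$ classes of forms, up to sign, and has at most $2760$ monogenizations. For general $n$, the best known bounds are:

- $2^{4(n+5)(n-2)}$ monogenizations, due to Evertse [E2];
- $2^{5n^2}$ rational monogenizations, due to Evertse and Győry [EG1, Ch. 17], improving Bérczes, Evertse and Győry [BEG].

These results use bounds for unit equations that are exponential in the rank. The unit group of $K$ already has rank at least $n/2-1$, so $\exp(Cn)$ is the natural limit of that approach. We go below this limit.

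**Theorem 1.** *There is an absolute constant $C$ such that every order in a number field of degree $n\ge4$ has at most*
$$\exp\big(Cn^{39/40}\log^2n\big)$$
*rational monogenizations.*

**Corollary 2.** *After increasing $C$, the same bound holds for*

1. *the number of monogenizations of the order, and hence for the number of solutions of its index form equation $I(x)=\pm1$;*
2. *the number of $\mathrm{GL}_2(\mathbb Z)$-classes of integral binary $n$-ic forms whose invariant order is isomorphic to it.*

*Proof.* (1) Suppose $\beta$ and $\gamma=(a\beta+b)/(c\beta+d)$ are both integral, with $ad-bc=\pm1$. Then $f_\beta(d,-c)=\pm1$, and $(c,d)$ determines $\gamma$ up to sign and translation. This Thue equation has $O(n)$ solutions by Bombieri and Schmidt [BoS].

(2) A primitive form is determined up to sign by a root. A form $f$ of content $c$ has invariant order $\mathbb Z+cR_{f/c}$, and this order determines both $c$ and $R_{f/c}$ (see [Bh, §2.1]). ∎

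Győry has asked whether a polynomial bound holds (see the survey [EG2]). We do not settle that question, and we have not optimized the exponent $39/40$.

**Method.** We first reduce to solutions of comparable height (§3). If there are many, the discriminant must be small compared with that height, and the roots cannot cluster too tightly (§5). The conjugates of two solutions are then jointly equidistributed, either on $\mathbb P^1\times\mathbb P^1$ or on a curve of low degree (§§7–9). So the solutions give nearly equidistant codes of length $n$, and such codes have subexponential size (§6).

Several ingredients adapt known ideas. Section 3 is Roth's method with a different target in each variable, as in work of Esnault–Viehweg and Bombieri–van der Poorten. Lemma 5 is Hermite–Julia reduction. Lemma 6 uses Hamidoune's isoperimetric method, which Bachoc, Serra and Zémor carried over to field extensions. Lemma 8 is an argument of Elias–Bassalygo type. Lemma 10 is a finite, quantitative version of the variational principle of Szpiro–Ullmo–Zhang, Yuan, and Berman–Boucksom–Witt Nyström.

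## 2. Notation and quoted results

All implied constants are absolute. By the bound $2^{5n^2}$, we may assume that $n$ is sufficiently large. Put
$$L=n^{1/40},\qquad k=\lceil n/L\rceil,\qquad \delta=\lceil L^6\rceil .$$

We write $\mathbb E$ for a uniform average unless another distribution is specified. The conjugates of $\xi\in K$ are $\xi_i\in\overline{\mathbb Q}\subset\mathbb C$, for $i\in[n]=\{1,\dots,n\}$. The Galois group acts transitively on $[n]$. We write $\operatorname{ht}$ for the absolute logarithmic Weil height.

Let $D$ be the discriminant of $R$, and put $\Delta=\log|D|/(n(n-1))$. Let $\kappa_\beta=\frac1n\log f_\beta(1,0)$. This is the nonarchimedean part of $\operatorname{ht}(\beta)$.

For a quadruple $q=(a,b,c,d)$ of distinct indices, put
$$\operatorname{cr}_q(\beta)=\frac{(\beta_a-\beta_c)(\beta_b-\beta_d)}{(\beta_a-\beta_d)(\beta_b-\beta_c)} .$$
Then $1-\operatorname{cr}_{abcd}=\operatorname{cr}_{acbd}$ and $\operatorname{cr}_{abcd}=\operatorname{cr}_{abci}\operatorname{cr}_{abid}$.

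We use standard facts about heights, including Siegel's lemma and Gelfond's inequality [BG], together with the following results.

**(A)** [E3, §2]. The order $R_\beta$ depends only on the $\mathrm{GL}_2(\mathbb Z)$-class of $\beta$, and has the same discriminant as $f_\beta$. If $R_\beta=R_\gamma$, then every $\operatorname{cr}_q(\gamma)/\operatorname{cr}_q(\beta)$ is a unit. If in addition $\beta$ and $\gamma$ are $\mathrm{GL}_2(\mathbb Q)$-equivalent, then they are $\mathrm{GL}_2(\mathbb Z)$-equivalent.

**(B)** [W2, Theorem 2.9]. The scheme $\operatorname{Spec}R_\beta$ is the subscheme $f_\beta=0$ of $\mathbb P^1_{\mathbb Z}$. Restricting $\mathcal O(1)$ to it shows that $R_\beta+R_\beta\beta$ is an invertible fractional ideal, containing $R_\beta$ with index $f_\beta(1,0)$.

**(C)** Beukers–Zagier [BZ]; see also [BS, §2]. Let $\lambda\ne0,1$ be algebraic. Suppose $(1,1)$, $(u,v)$, $(u',v')$ are distinct solutions in $(\overline{\mathbb Q}^{\times})^2$ of $\lambda u+(1-\lambda)v=1$. Then $\operatorname{ht}(u)+\operatorname{ht}(v)+\operatorname{ht}(u')+\operatorname{ht}(v')$ is at least an absolute positive constant.

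**(D)** A weak form of Evertse's version of Roth's lemma [E1]. There is an absolute constant $A$ with the following property. Let $m\ge2$, and let $0\ne F\in\mathbb Z[X_1,\dots,X_m]$ have degree at most $d_\nu$ in $X_\nu$ and coefficients bounded by $\|F\|$. Suppose that
$$d_\nu/d_{\nu+1}\ge m^A\quad(\nu<m),\qquad d_\nu\operatorname{ht}(\lambda_\nu)\ge m^{Am}(d_1+\log\|F\|)\quad(\nu\le m).$$
Then some derivative $\partial^{\mathbf i}F$ with $\sum i_\nu/d_\nu\le1$ is nonzero at $(\lambda_1,\dots,\lambda_m)$.

**(E)** Warren [Wa]. If $P$ is a nonzero real polynomial on $\mathbb R^p$ of degree at most $d$, where $d\geq 1$, then $\{P\ne0\}$ has at most $6(2d)^p$ connected components.

Throughout, $\mathcal A$ is a finite set of pairwise $\mathrm{GL}_2(\mathbb Z)$-inequivalent elements $\beta$ with $R_\beta=R$. We must prove that $|\mathcal A|\le n^{O(k\log n)}$.

## 3. There are few height scales

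**Proposition 3.** *Let $E$ be a number field of degree $s$. Let $\Lambda\subset E\setminus\{0,1\}$ be a set on which the fractional ideals $(\lambda)$ and $(1-\lambda)$ are constant. Then the numbers $1+\operatorname{ht}(\lambda)$, for $\lambda\in\Lambda$, lie in $O(s^3\log 2s)$ intervals of the form $[x,2x)$.*

*Proof.* Let $\lambda_0\in\Lambda$ have least height. Put $m=800s^3$, and let $A'$ be a large absolute constant. It suffices to exclude elements $\lambda_1,\dots,\lambda_m\in\Lambda$ whose heights $h_\nu$ satisfy
$$h_1\ge m^{A'm}(1+\operatorname{ht}\lambda_0),\qquad h_{\nu+1}\ge2m^Ah_\nu .$$
Suppose they exist. Put $d_\nu=\lceil T/h_\nu\rceil$, with $T$ so large that $d_\nu h_\nu\le1.01T$.

For an embedding $\sigma:E\to\mathbb C$, choose among $X_\nu$, $X_\nu-1$, $1/X_\nu$ the function $t_\nu$ of smallest modulus at $\sigma\lambda_\nu$. Write this modulus as $\exp(-Tw_{\sigma\nu}/d_\nu)$, so that $w_{\sigma\nu}\ge0$. At any $z\in\mathbb C\setminus\{0,1\}$, at most one of $|1/z|$, $|1/(z-1)|$, $|z|$ exceeds $2$. Also, the nonarchimedean parts of the heights of $1/\lambda$, $1/(\lambda-1)$, $\lambda$ are constant on $\Lambda$. Hence
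$$\mathbb E_\sigma\, Tw_{\sigma\nu}/d_\nu=3h_\nu+O(1+\operatorname{ht}\lambda_0).$$
It follows that $2.9\le\mathbb E_\sigma w_{\sigma\nu}\le3.1$ and $w_{\sigma\nu}\le4s$.

For $F$ of multidegree at most $(d_\nu)$, let $F_\sigma$ be the polynomial obtained by writing $F$ in the variables $t_\nu$ and multiplying by $t_\nu^{d_\nu}$ whenever $t_\nu=1/X_\nu$. We require every monomial $t^{\mathbf j}$ occurring in $F_\sigma$ to satisfy
$$\sum_\nu w_{\sigma\nu}j_\nu/d_\nu\ge\tfrac12\sum_\nu w_{\sigma\nu}-m/10 .$$
By Chebyshev's inequality, this excludes a proportion at most $400s^2/m=1/(2s)$ of the monomials for each $\sigma$. Siegel's lemma therefore gives a nonzero integral $F$ meeting all these requirements, with $\log\|F\|\ll md_1$.

By (D), some divided derivative $F^*=\partial^{\mathbf i}F/\mathbf i!$ with $\sum i_\nu/d_\nu\le1$ is nonzero at $\lambda=(\lambda_\nu)$. The monomials of $F^*_\sigma$ arise from those of $F_\sigma$ by changing each $j_\nu$ by $\pm i_\nu$. Thus
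$$\log|\sigma F^*(\lambda)|\le\sum_\nu d_\nu\log^+|\sigma\lambda_\nu|+O(md_1)-T\Big(\tfrac12\sum_\nu w_{\sigma\nu}-\frac m{10}-4s\Big).$$
The product formula now gives $0\le T(1.01m-1.35m+4s)+O(mT/h_1)$, which is false. ∎

Put $\mathfrak h(\beta)=1+\mathbb E_q\operatorname{ht}(\operatorname{cr}_q\beta)$. This is within a factor $n^4$ of $1+\max_q\operatorname{ht}(\operatorname{cr}_q\beta)$. By (A), Proposition 3 applies to each $q$, with $s\le n^4$. So the values of $\mathfrak h$ lie in $n^{O(1)}$ dyadic intervals. **We may therefore assume that $h\le\mathfrak h(\beta)<2h$ on $\mathcal A$, for a fixed $h\ge1$.**

The set of quadruples is Galois stable, so
$$\mathbb E_q\big|\log|\operatorname{cr}_q\beta|\big|\le4h. \tag{1}$$

## 4. A gap principle and reduction

Put $\rho(\beta,\gamma)=\mathbb E_q\big|\log|\operatorname{cr}_q\gamma/\operatorname{cr}_q\beta|\big|$. By (A), this equals $2\,\mathbb E_q\operatorname{ht}(\operatorname{cr}_q\gamma/\operatorname{cr}_q\beta)$.

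**Lemma 4.** *There is an absolute $c_0>0$ such that, among any three distinct elements of $\mathcal A$, some pair has $\rho\ge c_0h$.*

*Proof.* Let $\beta\ne\gamma$ be in $\mathcal A$. Call a set $\{i:g\beta_i=\gamma_i\}$, with $g\in\mathrm{PGL}_2(\overline{\mathbb Q})$, a *block* if it has at least three elements. Any three indices lie in exactly one block. We have $\operatorname{cr}_q\beta=\operatorname{cr}_q\gamma$ exactly when $q$ lies in a block; call such $q$ *bad*.

If $[n]$ were a block, then $g$ would be rational, contrary to (A). So every block has a distinct Galois conjugate, which meets it in at most two points. Hence every block has size at most $n/2+1$.

Suppose $q$ is not bad. Put $\lambda=\operatorname{cr}_q\beta$, $u=\operatorname{cr}_q\gamma/\lambda$ and $v=(1-\operatorname{cr}_q\gamma)/(1-\lambda)$. Then $\lambda=(1-v)/(u-v)$, so
$$\operatorname{ht}\lambda\le\operatorname{ht}u+\operatorname{ht}v+\log2 .$$
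If $q=(a,b,c,d)$ is bad, use $\operatorname{cr}_{abcd}=\operatorname{cr}_{abci}\operatorname{cr}_{abid}$ and average over the at least $n/2-1$ indices $i$ outside its block. Neither new quadruple is bad, and each quadruple is used with total weight $O(1)$. Therefore $h\ll1+\rho(\beta,\gamma)$. This proves the lemma when $h$ exceeds an absolute constant.

For bounded $h$, we estimate the proportion of bad quadruples. At most ten blocks have size greater than $n/10$, and their sizes sum to at most $n+90$. They account for a proportion at most $1/8+o(1)$. The other blocks account for at most $1/10$. So fewer than a quarter of the quadruples are bad.

Three distinct elements of $\mathcal A$ therefore have pairwise distinct cross-ratios for at least a quarter of all $q$. Apply (C) to these $q$ and average. ∎

**Lemma 5.** *Every $\beta\in\mathcal A$ is $\mathrm{GL}_2(\mathbb Z)$-equivalent to an element of height $O(h+\Delta)$.*

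*Proof.* Write $f_\beta(u)=\prod_i\det(v_i,u)$ with $v_i\in\mathbb C^2$. For a positive definite Hermitian form $N$ of determinant $1$, put $\mu(N)=\mathbb E_i\log\|v_i\|_N$. The formula for the discriminant gives
$$2\mu(N)=\Delta+\mathbb E_{i\ne j}\log\frac{\|v_i\|_N\|v_j\|_N}{|\det(v_i,v_j)|}. \tag{2}$$

Move three randomly chosen roots to $0,1,\infty$ by an element of $\mathrm{SL}_2(\mathbb C)$, and take the standard form in the new coordinates. Call the other roots $z_i$. The numbers $z_i$, $1-z_i$ and $1-z_j/z_i$ are cross-ratios. Each term in (2) is bounded by a constant plus a bounded number of their absolute log-moduli. Averaging over the three roots and using (1), we find $N$ with $\mu(N)\ll h+\Delta$.

Since $f_\beta$ is real, $\mu(\bar N)=\mu(N)$. The form $N_0=(N+\bar N)/\sqrt{\det(N+\bar N)}$ is real and has determinant $1$. In a basis where $N=\operatorname{diag}(1,1)$ and $\bar N=\operatorname{diag}(t,t^{-1})$, it equals $\operatorname{diag}(t^{1/2},t^{-1/2})$. Cauchy–Schwarz then gives $\mu_0:=\mu(N_0)\le\mu(N)$.

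Choose a basis $u_1,u_2$ of $\mathbb Z^2$ with $\|u_1\|\le\|u_2\|$ and $\|u_1\|\|u_2\|\le2$ in the norm $N_0$. Since $|f_\beta(u_1)|\ge1$, we have $\|u_1\|\ge e^{-\mu_0}$, and so $\|u_2\|\le2e^{\mu_0}$. In this basis the form has Mahler measure at most $(2e^{2\mu_0})^n$. ∎

From now on we use these representatives. Define
$$\chi(y,z)=\frac{|y-z|}{\sqrt{(1+|y|^2)(1+|z|^2)}},\qquad g^\beta_{ij}=-\log\chi(\beta_i,\beta_j)\ge0,\qquad t_i(\beta)=\max_{j\ne i}g^\beta_{ij}.$$
Also put $\mu_\beta=\kappa_\beta+\frac12\mathbb E_i\log(1+|\beta_i|^2)\le\operatorname{ht}(\beta)+1$. By (2), $\mathbb E_{i\ne j}g^\beta_{ij}\le2\mu_\beta$.

## 5. Many solutions force a small discriminant

**Lemma 6.** *There is an absolute $C_1$ with the following property. If $\mathcal B\subset\mathcal A$ and $|\mathcal B|>n^{C_1k}$, there are $\beta^{(1)},\dots,\beta^{(r)}\in\mathcal B$, with $r\le2L$ and repetitions allowed, whose $2^r$ multilinear monomials span $K$ over $\mathbb Q$.*

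*Proof.* Let $V\subset K$ be a subspace of dimension at most $3k$. We first count the $\beta\in\mathcal A$ with $V\cap\beta V\ne0$.

Write each such $\beta$ as $v/v'$ with $v,v'\in V$. Then $|\operatorname{cr}_q\beta|^2=P_q/P'_q$, for fixed real polynomials $P_q,P'_q$ of degree $8$ in the coordinates of $(v,v')$. Let $\tau$ run through a generic grid of spacing $c_0h/2$ covering $[-4n^4h,4n^4h]$. By (1), this interval contains every $\log|\operatorname{cr}_q\beta|$. Apply (E) to $\prod_{q,\tau}(P_q-e^{2\tau}P'_q)$. Two elements in the same component have $\rho\le c_0h/2$, so by Lemma 4 each component contains at most two. The count is thus $n^{O(k)}$. For large $C_1$ we conclude:
$$\text{if }\dim V\le3k,\text{ then }V\cap\beta V=0\text{ for more than half of the }\beta\in\mathcal B. \tag{3}$$

For any subspace $V$, put $\partial V=\mathbb E_{\beta\in\mathcal B}\dim(V+\beta V)-\dim V$. Then
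$$\partial(V\cap V')+\partial(V+V')\le\partial V+\partial V',\qquad\partial(\gamma V)=\partial V\quad(\gamma\in K^\times).$$
For the trace form we have $(V+\beta V)^\perp=V^\perp\cap\beta^{-1}V^\perp$, which gives $\partial V^\perp=\partial V$.

We claim that $\partial V>k$ whenever $2k\le\dim V\le n-2k$. Otherwise, choose $V$ in this range with $\partial V$ minimal and, subject to that, with least dimension. Duality gives $\dim V\le n/2$, and (3) gives $\dim V>3k$. Choose $\gamma\in\mathcal B$ with $\dim(V+\gamma V)\le\dim V+k$. Both $V\cap\gamma V$ and $V+\gamma V$ lie in the range, so both minimize $\partial$. But $\gamma V\ne V$, because $\gamma$ generates $K$. So $V\cap\gamma V$ is a smaller minimizer, a contradiction.

Now start with $V=\mathbb Q$ and repeatedly replace $V$ by $V+\beta V$. By (3), we can double the dimension until it is at least $2k$. By the claim, we can then add at least $k$ at each step until it exceeds $n-2k$. One more step gives $K$, by (3) applied to $V^\perp$. This takes at most $\log_2n+L+2\le2L$ steps. ∎

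**Proposition 7.** *After discarding $n^{O(k)}$ elements, either $\mathcal A$ is empty, or $\log|D|\ll Lnh$ and every $\beta\in\mathcal A$ satisfies*
$$\operatorname{ht}(\beta)\ll h,\qquad\sum_{i\in I}t_i(\beta)\le C_2Lnh\quad\text{whenever }|I|\le k. \tag{4}$$
*Here $C_2$ is absolute.*

*Proof.* Given elements as in Lemma 6, choose $n$ of their monomials that form a basis of $K$. These lie in $\prod_\nu(R+R\beta^{(\nu)})$. By (B), this ideal contains $R$ with index $\exp(n\sum_\nu\kappa_{\beta^{(\nu)}})$.

Form the matrix of conjugates of this basis, and divide row $i$ by $\prod_\nu(1+|\beta_i^{(\nu)}|^2)^{1/2}$. The resulting rows $z_i$ satisfy
$$\log|\det(z_i)|\ge\tfrac12\log|D|-n\sum_\nu\mu_{\beta^{(\nu)}}. \tag{5}$$
Each $z_i$ is a coordinate projection of the unit vector along $\bigotimes_\nu(1,\beta_i^{(\nu)})$. Since $\chi$ is the sine of the angle between lines, it follows that
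$$\|z_i\|\le1,\qquad\operatorname{dist}(z_i,\mathbb Cz_j)\le\sum_\nu\chi(\beta_i^{(\nu)},\beta_j^{(\nu)}). \tag{6}$$

We may assume $|\mathcal A|>n^{C_1k}$. Hadamard's inequality, (5) and Lemma 5 give $n(n-1)\Delta\ll nL(h+\Delta)$. As $L=o(n)$, this yields $\log|D|\ll Lnh$. Hence $\operatorname{ht}(\beta)\ll h$ and $t_i(\beta)\ll n^2h$ throughout $\mathcal A$.

For each $\beta$, let $I$ index the $k$ largest $t_i$, and choose $j(i)$ with $g^\beta_{i,j(i)}=t_i$. Colour $[n]$ red and blue at random, and keep the red $i\in I$ for which $j(i)$ is blue. Some colouring gives a set $I'\subset I$ with
$$j(I')\cap I'=\emptyset,\qquad\sum_{I'}t_i\ge\tfrac14\sum_It_i .$$
Define the *type* of $\beta$ to consist of $I'$ and the values $j(i)$ and $\lfloor t_i/h\rfloor$ for $i\in I'$. There are $n^{O(k)}$ types. Discard every type with at most $n^{C_1k}$ members.

Apply Lemma 6 to a remaining type, and let $\beta$ be any member of it. For each $i\in I'$, subtract a suitable multiple of $z_{j(i)}$ from $z_i$. Then (5) and (6) give
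$$-O(Lnh)\le\sum_{i\in I'}\big(\log r+h-t_i(\beta)\big),$$
which proves (4). ∎

We assume the conclusions of Proposition 7 from now on. In particular, $\mathbb E_it_i(\beta)\le C_2L^2h$.

## 6. Solutions as codewords

Put $H=C_3L^2h$, with $C_3$ a large absolute constant, and define
$$G(y,z)=-\tfrac12\log\big(\chi(y,z)^2+e^{-2H}\big)\in[-H,H],\qquad G^\beta_{ij}=G(\beta_i,\beta_j).$$

We compare $G^\beta$ with $g^\beta$ off the diagonal. If $g^\beta_{ij}\le H/2$, the entries differ by at most $e^{-H}$. Otherwise they differ by at most $g^\beta_{ij}$, and both $i$ and $j$ lie in $I=\{i:t_i>H/2\}$. By (4), $|I|<k$ and $|I|\le2C_2Lnh/H$. These pairs therefore contribute at most
$$|I|\sum_It_i\le2C_2^2n^2h/C_3 .$$
So we can fix $C_3$ such that $\mathbb E_{i\ne j}|G^\beta_{ij}-g^\beta_{ij}|\le c_0h/16$.

We also have $\rho(\beta,\gamma)\le4\,\mathbb E_{i\ne j}|g^\beta_{ij}-g^\gamma_{ij}|$. By Lemma 4, among any three elements of $\mathcal A$ some pair has $\mathbb E_{i,j}|G^\beta_{ij}-G^\gamma_{ij}|\ge c_0h/16$.

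Let $\ell(u)=\log\cosh u$. This function is even, convex and $1$-Lipschitz, and
$$\ell(u-v)=\log(e^{-2u}+e^{-2v})+u+v-\log2. \tag{7}$$
The identity $\log(a+b)=\int_0^\infty(e^{-s}-e^{-sa}e^{-sb})\,ds/s$ shows that
$$\sum_{a,b}c_ac_b\,\ell(u_a-u_b)\le0\qquad\text{for real }c_a\text{ with }\sum c_a=0. \tag{8}$$
Taking the points $0,u,u+v$ with coefficients $1,-2,1$ gives
$$\ell(u+v)\le2\ell(u)+2\ell(v). \tag{9}$$

Since $h\ge1$, convexity and the gap above give an absolute $c_1>0$ such that
$$\mathbb E_{\beta,\gamma\in\mathcal C}\,\mathbb E_{i,j}\,\ell(G^\beta_{ij}-G^\gamma_{ij})\ge c_1h\qquad\text{for all }\mathcal C\subset\mathcal A\text{ with }|\mathcal C|\ge3. \tag{10}$$

**Lemma 8.** *Let $\psi_\beta\in[-H,H]^n$ be vectors indexed by a nonempty finite set $\mathcal C$. Put $\mathrm d(\beta,\gamma)=\mathbb E_i\,\ell(\psi_\beta(i)-\psi_\gamma(i))$. Let $m\in[n]$ and $1/n\le\eta\le1$. Suppose there is a number $\Theta$ with $|\mathrm d(\beta,\gamma)-\Theta|\le\eta h$ for all but a proportion $n^{-6m}$ of the pairs in $\mathcal C^2$. Then both $\Theta$ and $\mathbb E\,\mathrm d$ are $O(\eta hn/m)$.*

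*Proof.* Put $a_i=\mathbb E_{\beta,\gamma}\ell(\psi_\beta(i)-\psi_\gamma(i))$, and let $J$ index the $m$ largest $a_i$. Partition $\mathcal C$ according to the values $\lfloor\psi_\beta(i)/(\eta h)\rfloor$ for $i\in J$. There are at most $n^{2m}$ classes. Let $\mathbb E'$ denote expectation when $\beta$ is uniform and $\gamma$ is uniform in the class of $\beta$.

Apply (8) to the difference between the distribution of $\psi_\beta(i)$ on a class and its distribution on $\mathcal C$. Averaging over classes, weighted by size, gives $\mathbb E'\ell(\psi_\beta(i)-\psi_\gamma(i))\le a_i$ for every $i$. For $i\in J$, the left side is at most $\eta h$. Hence
$$\mathbb E'\mathrm d\le(1-m/n)\,\mathbb E\,\mathrm d+\eta h .$$

The classes of density less than $n^{-2m-2}$ have total density at most $n^{-2}$. So the exceptional pairs have $\mathbb E'$-probability at most $n^{-2}+n^{2m+2-6m}\le2n^{-2}$. Since $|\mathrm d-\Theta|\le nh$ always, both $\mathbb E\,\mathrm d$ and $\mathbb E'\mathrm d$ equal $\Theta+O(\eta h)$. The result follows. ∎

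## 7. Equidistribution

Let $\xi_1,\dots,\xi_M$ be linearly independent complex functions on a finite set $\Omega$, with span $V$. For an $M$-element set $I\subset\Omega$, put $\mathsf D_I=|\det(\xi_a(\omega))_{a\le M,\ \omega\in I}|$.

A *weight* $w:\Omega\to\mathbb R$ defines the norm $\|\xi\|_w^2=\sum_\omega|\xi(\omega)|^2e^{-2w(\omega)}$. Write $w(I)=\sum_{\omega\in I}w(\omega)$. Call $w$ *admissible* if
$$\|\xi_1\wedge\dots\wedge\xi_M\|_w^2=\sum_I\mathsf D_I^2\,e^{-2w(I)}\le1 .$$
Call a probability measure $\nu$ on $\Omega$ *$B$-extremal* if there is a random $M$-element set $I$ such that
$$\Pr(\omega\in I)=M\nu(\omega)\ \text{ for all }\omega,\qquad\mathbb E\big[\log\mathsf D_I-w(I)\big]\ge-MB .$$

Our extremal measures come from the product formula. Suppose the Galois group acts on $\Omega$, and the $\xi_a$ are equivariant with algebraic values. If $\mathsf D_I\ne0$, averaging over Galois automorphisms $\sigma$ gives
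$$\mathbb E_\sigma\log\mathsf D_{\sigma I}\ge-\sum_{\omega\in I}\operatorname{ht}_0\big(\xi_1(\omega),\dots,\xi_M(\omega)\big), \tag{11}$$
where $\operatorname{ht}_0$ is the nonarchimedean part of the affine height.

**Lemma 9.** *Let $\beta\in\mathcal A$ and $1\le d\le n$. The functions $i\mapsto\beta_i^a$ on $[n]$, for $0\le a<d$, have an admissible weight $w^\beta$ with*
$$\mathbb E_iw^\beta(i)\le-(d-1)\kappa_\beta+O(H).$$

*Proof.* Put $r_i=\frac12e^{-t_i(\beta)}$. The open discs with centres $\beta_i$ and radii $r_i$ are disjoint. Integrate $\log|y-z|$ against the uniform measures on their boundary circles. This gives the matrix with entries $b_{ij}=\log|\beta_i-\beta_j|$ for $i\ne j$, and $b_{ii}=\log r_i$. The logarithmic kernel is negative on measures of total mass zero [ST, Lemma I.1.8]. So $\sum c_ic_jb_{ij}\le0$ whenever $\sum c_i=0$.

Take $c=1_I-d/n$ with $|I|=d$, and put $U_i=\mathbb E_jb_{ij}$ and $\bar b=\mathbb E_iU_i$. Vandermonde's formula gives
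$$\log\mathsf D_I\le\sum_{i\in I}\Big(dU_i-\frac d2\bar b-\frac12\log r_i\Big).$$
Let $w^\beta(i)$ be the summand plus $\frac12\log n$. This weight is admissible, and its mean is $d\bar b/2+O(H)$. Finally,
$$\bar b\le\frac{\log|D|}{n^2}-2\Big(1-\frac1n\Big)\kappa_\beta ,$$
so $d\bar b/2\le O(Lh)-(d-1)\kappa_\beta$ by Proposition 7. ∎

**Lemma 10.** *Suppose $|\Omega|\le n^2$ and $w$ is admissible. Let $y,y':\Omega\to\mathbb C$, and let $W$ be the span of $1,y,y',yy'$. Suppose $\dim(VW)\le(1+\varepsilon)M$, where $0<\varepsilon\le1$. Let $\nu,\nu'$ be $B$-extremal, with $B\ge H$. Then, for all $z,z'\in\mathbb C$,*
$$\Big|\int\ell\big(G(y,z)-G(y',z')\big)\,d(\nu-\nu')\Big|\ll\sqrt{\varepsilon BH}.$$

*Proof.* Put $t=\lceil\sqrt{B/(\varepsilon H)}\rceil$. First let $Q,Q'\in W$ vanish nowhere, and put $T=Q/Q'$ and $b=\max_\Omega\big|\log|T|\big|$. For $s\in\mathbb Z$, define
$$\Phi(s)=\log\|T^s\xi_1\wedge\dots\wedge T^s\xi_M\|_w .$$

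We have $\dim(V+TV)=\dim(Q'V+QV)\le(1+\varepsilon)M$. So $V_0=V\cap T^{-t}V$ has codimension at most $t\varepsilon M$ in both $V$ and $T^{-t}V$.

The numbers $\Phi(t)-\Phi(0)$ and $\Phi(0)-\Phi(-t)$ are the logarithms of the factors by which $T^t$ scales the top exterior powers of $V$ and $T^{-t}V$. Each differs from the corresponding number for $V_0$ by at most $t\varepsilon M\cdot tb$, because the induced maps on the quotients have singular values in $[e^{-tb},e^{tb}]$. Since $\Phi(0)\le0$, we obtain
$$\Phi(t)+\Phi(-t)\le2t^2\varepsilon Mb .$$

On the other hand, $\Phi(s)\ge\log\mathsf D_I-w(I)+s\sum_I\log|T|$ for every $I$. Average this using $\nu$ for $s=t$, and using $\nu'$ for $s=-t$. Together with the same argument with $\nu$ and $\nu'$ exchanged, this gives
$$\Big|\int\log|T|\,d(\nu-\nu')\Big|\le2B/t+2t\varepsilon b. \tag{12}$$

Next let $\phi=\frac12\log\big(\sum_a|Q_a|^2/\sum_a|Q'_a|^2\big)$, where $Q_a,Q'_a\in W$, both sums are everywhere positive, and $|\phi|\ll H$. Take $Q$ and $Q'$ to be combinations of the $Q_a$ and of the $Q'_a$ with independent standard complex Gaussian coefficients. Then $\mathbb E\log|T|=\phi$ pointwise. A standard complex Gaussian $Z$ has $\mathbb E\,e^{|\log|Z||}<\infty$, so $\mathbb E\,b\ll H+\log|\Omega|\ll H$. Averaging (12) gives
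$$\Big|\int\phi\,d(\nu-\nu')\Big|\ll\sqrt{\varepsilon BH}.$$

Finally, $e^{-2G(y,z)}$ is a ratio of positive definite Hermitian forms in $(1,y)$. By (7), the function in the lemma is a constant plus a fixed linear combination of three such functions $\phi$. ∎

## 8. Unrelated solutions

Call $\beta,\gamma\in\mathcal A$ *related* if $P(\beta,\gamma)=0$ for some nonzero $P\in\mathbb Q[X,Y]$ of degree less than $\delta$ in each variable. Put $m=C_4k$, where $C_4$ is a large absolute integer constant.

**Proposition 11.** *A set of pairwise unrelated elements of $\mathcal A$ has size $n^{O(k)}$.*

*Proof.* Let $\beta,\gamma$ be unrelated. On $\Omega=[n]^2$, put $y(i,j)=\beta_i$ and $y'(i,j)=\gamma_j$. Use the $M=\delta^2$ functions $y^ay'^b$ with $0\le a,b<\delta$. Take the weights of Lemma 9 with $d=\delta$. The weight $w^\beta(i)+w^\gamma(j)$ is admissible, because the Gram matrix is a Kronecker product. We can take $\varepsilon=3/\delta$.

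Two measures are $O(H)$-extremal:

- *The uniform measure on the diagonal.* The elements $\beta^a\gamma^b$ are linearly independent in $K$, so $\mathsf D_I\ne0$ for some subset $I$ of the diagonal. Use its Galois conjugates. The right side of (11) is $-M(\delta-1)(\kappa_\beta+\kappa_\gamma)$.
- *The uniform measure on $\Omega$.* Use $\sigma I_0\times\sigma'I_0$, where $|I_0|=\delta$ and $\sigma,\sigma'$ are independent. The determinant is a product of $\delta$-th powers of two Vandermonde determinants. Applying (11) to each gives the same lower bound.

Let $\psi_\beta$ and $\psi_\gamma$ be any columns of $G^\beta$ and $G^\gamma$. Since $H/\sqrt\delta\ll h/L$, Lemma 10 gives
$$\mathbb E_i\,\ell(\psi_\beta(i)-\psi_\gamma(i))=\mathbb E_{i,j}\,\ell(\psi_\beta(i)-\psi_\gamma(j))+O(h/L). \tag{13}$$

We now choose the columns. Put $c_2=c_1/18$. Suppose every column $\psi$ of $G^\beta$ has $\mathbb E_{i,j}\ell(\psi(i)-\psi(j))\le c_2h$. By the symmetry of $G^\beta$ and (9), there is a constant $b_\beta\in[-H,H]$ with $\mathbb E_{i,j}\ell(G^\beta_{ij}-b_\beta)\le4c_2h$. Two such elements with $|b_\beta-b_\gamma|\le c_2h$ satisfy $\mathbb E_{i,j}\ell(G^\beta_{ij}-G^\gamma_{ij})\le17c_2h$. By (10), there are only $O(L^2)$ such elements, and we discard them.

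For each remaining $\beta$, choose a column $\psi_\beta$ with $\mathbb E_{i,j}\ell(\psi_\beta(i)-\psi_\beta(j))>c_2h$. Sort these elements by the histogram of $\psi_\beta$, using bins of width $h/L$. There are $n^{O(L^3)}$ histograms. Within one class, the right side of (13) is $\Theta+O(h/L)$ for a constant $\Theta\ge c_2h$.

Suppose a class has at least $n^{6m}$ members. Then Lemma 8 applies, with the pairs $\beta=\gamma$ as the only exceptions. It gives $\Theta\ll hn/(Lm)\le h/C_4$, which is impossible for large $C_4$. ∎

## 9. Related solutions

**Proposition 12.** *For each $\alpha\in\mathcal A$, the set $\mathcal B$ of elements related to $\alpha$ has size $n^{O(k\log n)}$.*

The proof has five steps. We use repeatedly that $\delta^3=o(k)$.

### Step 1. The curves and their heights

For $\beta\in\mathcal B$, choose an irreducible $P_\beta\in\mathbb Z[X,Y]$, of degree less than $\delta$ in each variable, with $P_\beta(\alpha,\beta)=0$. It involves both variables. Its leading coefficient and discriminant with respect to $Y$ are nonzero polynomials of degree less than $n$, so they do not vanish at $\alpha$.

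By Hensel's lemma, there is a unique $y_\beta\in K[[x-\alpha]]$ with constant term $\beta$ and $P_\beta(x,y_\beta)=0$. Put
$$F_\beta=\mathbb Q(x,y_\beta)\subset K((x-\alpha)),\qquad n_\beta=[F_\beta:\mathbb Q(x)]<\delta .$$

We claim that $\log\|P_\beta\|\ll\delta h$. Consider the space of rational polynomials of degree less than $2\delta$ in each variable that vanish at $(\alpha,\beta)$. It has dimension at least $\delta^2$. It is cut out by at most $4\delta^2$ of the conjugate linear equations, each of height $O(\delta h)$. So it has height $O(\delta^3h)$, and Minkowski's theorem gives a nonzero integral member $P$ with $\log\|P\|\ll\delta h$.

The resultant of $P$ and $P_\beta$ with respect to $Y$ has degree less than $n$ and vanishes at $\alpha$. Hence $P_\beta$ divides $P$, and Gelfond's inequality proves the claim. Consequently,
$$\sum_{y:\ P_\beta(\alpha_i,y)=0}\operatorname{ht}(y)\ll\delta h. \tag{14}$$
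These roots have degree at most $n\delta$, so they satisfy $\log|y|\le n^2h$.

Let $E\supset\mathbb Q(x)$ be a subfield of a compositum of fields $F_\beta$. Let $\Omega_E$ be the set of pairs $(i,\tau)$, where $i\in[n]$ and $\tau:E\to\overline{\mathbb Q}((x-\alpha_i))$ is a $\mathbb Q(x)$-embedding. These are the points above the $\alpha_i$ on the curve with function field $E$. Each fibre of $\Omega_E\to[n]$ has exactly $[E:\mathbb Q(x)]$ points, since every $P_\beta$ splits over $\overline{\mathbb Q}[[x-\alpha_i]]$.

Functions regular at these points are evaluated by taking constant terms. The Galois group acts compatibly on $\Omega_E$. The $i$-th embedding of $K$ gives a distinguished point $o_i$ in the $i$-th fibre, and $y_\beta(o_i)=\beta_i$ when $y_\beta\in E$.

### Step 2. Equidistribution on the curves

Let $\beta,\gamma\in\mathcal B$, and put $E=F_\beta F_\gamma$, $y=y_\beta$ and $y'=y_\gamma$. We claim that, for all $z,z'\in\mathbb C$,
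$$\mathbb E_i\,\ell\big(G(\beta_i,z)-G(\gamma_i,z')\big)=\mathbb E_{\omega\in\Omega_E}\,\ell\big(G(y(\omega),z)-G(y'(\omega),z')\big)+O(hL^{-7}). \tag{15}$$

Put $N=[E:\mathbb Q(x)]\le\delta^2$. Choose a basis $\theta_1,\dots,\theta_N$ of $E/\mathbb Q(x)$ from the monomials $y^ay'^b$ with $a<n_\beta$ and $b<n_\gamma$. Put $d=\lfloor n/(2N)\rfloor$. On $\Omega_E$ we use the $M=dN\ge n/4$ functions $x^a\theta_s$ with $0\le a<d$.

Measure degrees of divisors of $E$ over $\mathbb Q$. The polar divisors of $y$ and $y'$ each have degree at most $\delta^2$. Our functions, and their products with $1,y,y',yy'$, lie in the Riemann–Roch space of
$$\mathfrak D=(d-1)(x)_\infty+\delta(y)_\infty+\delta(y')_\infty .$$
This space has dimension at most $\deg\mathfrak D+N\le M+2\delta^3$. So we can take $\varepsilon=8\delta^3/n$.

There are two kinds of sets $I$ with $\mathsf D_I\ne0$:

- *Some subset of $\{o_1,\dots,o_n\}$.* The distinguished place has degree $n>\deg\mathfrak D$. So evaluation there embeds the rational span of our functions into $K$.
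- *Any union of $d$ fibres.* The discriminant of the basis $(\theta_s)$ is a nonzero element of $\mathbb Q(x)$ of degree at most $4\delta^3<n$. So the matrix $(\theta_s(\omega))$ is invertible on each fibre. If $\sum_sp_s(x)\theta_s$ vanishes on $d$ fibres and $\deg p_s<d$, then every $p_s$ is zero.

The Galois conjugates of these sets give the uniform measures on $\{o_i\}$ and on $\Omega_E$, respectively.

Take $w^\alpha$ from Lemma 9. For $\omega$ in the $i$-th fibre, put
$$w(\omega)=w^\alpha(i)+\log N+n_\beta\log^+|y(\omega)|+n_\gamma\log^+|y'(\omega)| .$$
Cauchy–Schwarz gives $\|\sum_sp_s(x)\theta_s\|_w^2\le\sum_s\|p_s(\alpha)\|^2_{w^\alpha}$, so $w$ is admissible. For either kind of $I$, (11) and Lemma 9 give
$$\mathbb E_\sigma\big[\log\mathsf D_{\sigma I}-w(\sigma I)\big]\ge-\sum_{\omega\in I}\big(O(H)+n_\beta\operatorname{ht}y(\omega)+n_\gamma\operatorname{ht}y'(\omega)\big)\ge-O(M\delta h).$$
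The last inequality uses (4) for the first kind and (14) for the second.

Both measures are therefore $O(\delta h)$-extremal. Lemma 10 now proves (15), since
$$\sqrt{(\delta^3/n)\cdot\delta h\cdot H}\ll L\delta^2n^{-1/2}h\ll hL^{-7}.$$

### Step 3. A base over which most pairs are linearly disjoint

For a finite extension $F$ of $\mathbb Q(x)$ inside $K((x-\alpha))$, put $\mathcal B_F=\{\beta\in\mathcal B:F\subset F_\beta\}$. Let $Z=n^{7m}$, and choose $F$ to maximize $|\mathcal B_F|\,Z^{\log_2[F:\mathbb Q(x)]}$. Then
$$|\mathcal B|\le Z^{\log_2\delta}|\mathcal B_F|,\qquad|\mathcal B_{F'}|\le|\mathcal B_F|/Z\quad\text{for all }F'\supsetneq F. \tag{16}$$

Fix $\beta\in\mathcal B_F$, and let $\tilde F_\beta$ be the normal closure of $F_\beta/F$. Its Galois group embeds in $S_\delta$, so it is generated by at most $\log_2\delta!$ elements. Every subgroup of index at most $\delta$ is the stabilizer of $1$ under some homomorphism to $S_\delta$. So there are at most $e^{\delta^3}$ such subgroups.

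Let $\gamma\in\mathcal B_F$. If $F_\gamma$ and $F_\beta$ are not linearly disjoint over $F$, then $F_\gamma\cap\tilde F_\beta$ properly contains $F$ and corresponds to one of these subgroups. By (16), the number of such $\gamma$ is at most
$$e^{\delta^3}|\mathcal B_F|/Z. \tag{17}$$

### Step 4. Sorting the curves by their shape

Put $X=\Omega_F$. First sort $\mathcal B_F$ by the degree $r=[F_\beta:F]\le\delta$.

Let $Q_\beta\in F[Y]$ be the monic minimal polynomial of $y_\beta$ over $F$, multiplied by the leading coefficient of $P_\beta(x,Y)$. Then $P_\beta/Q_\beta$ is monic. Gauss's lemma at each place of $F$ shows that the coefficients of $Q_\beta$ lie in the Riemann–Roch space $U$ of $\delta(x)_\infty$. So $Q_\beta$ is a point of the fixed real vector space $\mathcal P=U^{r+1}\otimes_{\mathbb Q}\mathbb R$, and
$$\dim\mathcal P\le(r+1)(\delta+1)[F:\mathbb Q(x)]\le4\delta^2 .$$

For $Q\in\mathcal P$ and $\omega\in X$, evaluating the coefficients gives $Q_\omega\in\mathbb C[Y]$. When $Q=Q_\beta$, this polynomial has $r$ distinct roots, namely the values of $y_\beta$ above $\omega$.

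Let $\tau$ run through a grid of spacing $h/n$ covering $[-n^2h,2n^2h]$, chosen so that every $e^{2\tau}$ is transcendental. Write $y_a$ and $y'_b$ for the roots of $Q_\omega$ and $Q_{\omega'}$. For all $\omega,\omega',\tau$, consider
$$\prod_{a,a'}\big(y_a\overline{y_{a'}}-e^{2\tau}\big),\qquad\prod_{a,a',b,b'}\Big((y_a-y'_b)\overline{(y_{a'}-y'_{b'})}-e^{2\tau}\Big).$$
After multiplication by powers of the leading coefficients and their complex conjugates, these are polynomial functions on $\mathcal P$ of degree $n^{O(1)}$. Add to this list the leading coefficients and discriminants of all the $Q_\omega$. No function in the list vanishes at any $Q_\beta$. Applying (E) to the product of their squared moduli sorts $\mathcal B_F$ into $n^{O(\delta^2)}$ classes. Let $\mathcal C$ be a largest class.

Label the roots for one member of $\mathcal C$, and continue the labels along paths in the component. For each $\beta\in\mathcal C$ this gives roots $y_\beta(a)$, indexed by $a\in X\times[r]$. Along these paths, no quantity $\log|y(a)|$ or $\log|y(a)-y(b)|$ crosses a grid point.

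The function $G(y,z)$ is $1$-Lipschitz in each of $\log|y|$, $\log|z|$ and $\log|y-z|$. Replacing a modulus below $e^{-n^2h}$ by zero changes it by $O(h/n)$. Hence there is a single symmetric function $\Gamma$ with values in $[-H,H]$ such that
$$G(y_\beta(a),y_\beta(b))=\Gamma(a,b)+O(h/n)\qquad(\beta\in\mathcal C,\ \ a,b\in X\times[r]). \tag{18}$$

By (17), the proportion of pairs in $\mathcal C^2$ whose fields are not linearly disjoint over $F$ is at most $e^{\delta^3}n^{O(\delta^2)}/Z\le n^{-6m}$.

### Step 5. Applying the coding lemma

For $\beta\in\mathcal C$, define $a_\beta(i)\in\{o_i\}\times[r]$ by $y_\beta(a_\beta(i))=\beta_i$. Fix $b\in X\times[r]$, and put $\psi_\beta(i)=\Gamma(a_\beta(i),b)$.

Suppose $F_\beta$ and $F_\gamma$ are linearly disjoint over $F$. Then $\Omega_{F_\beta F_\gamma}=\Omega_{F_\beta}\times_X\Omega_{F_\gamma}$. Apply (15) with $z=y_\beta(b)$ and $z'=y_\gamma(b)$, and use (18). This gives
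$$\mathbb E_i\,\ell(\psi_\beta(i)-\psi_\gamma(i))=\mathbb E_{\omega\in X}\,\mathbb E_{s,s'\in[r]}\,\ell\big(\Gamma((\omega,s),b)-\Gamma((\omega,s'),b)\big)+O(hL^{-7}).$$
The main term does not depend on $\beta$ or $\gamma$. So Lemma 8 gives, for every $b$,
$$\mathbb E_{\beta,\gamma\in\mathcal C}\,\mathbb E_i\,\ell\big(\Gamma(a_\beta(i),b)-\Gamma(a_\gamma(i),b)\big)\ll\frac{hn}{L^7m}\ll\frac h{C_4\delta}. \tag{19}$$

To compare $\Gamma(a_\beta(i),a_\beta(j))$ with $\Gamma(a_\gamma(i),a_\gamma(j))$, change one argument at a time and use (9). The argument held fixed has at most $r\le\delta$ possible values, and we bound each term by the sum over those values. Then (18), (19) and the symmetry of $\Gamma$ give
$$\mathbb E_{\beta,\gamma\in\mathcal C}\,\mathbb E_{i,j}\,\ell(G^\beta_{ij}-G^\gamma_{ij})\ll h/C_4+h/n .$$
The implied constant does not depend on $C_4$. For large $C_4$, (10) therefore forces $|\mathcal C|\le2$.

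Thus $|\mathcal B_F|\le n^{O(\delta^2)}$, and (16) gives $|\mathcal B|\le n^{O(k\log n)}$. This proves Proposition 12. ∎

## 10. Proof of Theorem 1

Choose a maximal pairwise unrelated subset of $\mathcal A$. By Proposition 11, it has $n^{O(k)}$ elements. Every element of $\mathcal A$ is related to one of them, so Proposition 12 gives $|\mathcal A|\le n^{O(k\log n)}$.

Restoring the $n^{O(k)}$ elements discarded in §5, and summing over the $n^{O(1)}$ height scales of §3, leaves a bound of the same form. Since $k=\lceil n^{39/40}\rceil$, the theorem follows. ∎

**Remark.** Any proof of a polynomial bound must use the assumption that $K$ is a field. Let $f$ be the product of the cyclotomic polynomials $\Phi_p$ over the primes $5\le p\le P$, and let $n=\deg f$. The elements $x^a$, for $a\in(\mathbb Z/\prod p)^\times$, are inequivalent generators of the reduced ring $\mathbb Z[x]/(f)$. Their number is $\prod(p-1)=\exp\big((1+o(1))\sqrt{n\log n}\big)$.
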